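\documentclass[a4paper,11pt,aps,eqsecnum,amsmath,amssymb]{revtex4}
\newcommand{\Str}{\operatorname{Str}}
\newcommand{\Sdet}{\operatorname{Sdet}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sG}{\mathsf{G}}

\begin{document}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{Integration over Efetov's superspaces and the Anderson transition on non-amenable graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Berezin integrals over the target spaces of Efetov's sigma model in the three Dyson classes. The integral of a superdeterminant over such a space is shown to equal an average over ordinary matrices with Cauchy distribution. This gives a positive representation of the model on any graph, and a lower bound for the correlation across an edge which holds whatever the rest of the graph is. As an application, we prove that Efetov's model has an Anderson transition on every non-amenable unimodular transitive graph. Examples are all non-amenable Cayley graphs and all regular tilings of the hyperbolic plane. The symmetry is broken as soon as a one-edge integral exceeds the spectral radius of the simple random walk. We also obtain purely absolutely continuous spectrum, in an interval of energies, for a multi-orbital Lloyd model on these graphs.
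\end{abstract}

\maketitle

\section{Introduction}

The supersymmetry method describes disordered conductors by Efetov's sigma model \cite{Efe83}, a lattice model whose spins $Q_x$ lie in a curved superspace. Its normalization rests on the Cauchy-like integral theorems of Parisi and Sourlas, Efetov, and Wegner. Kieburg, Kohler and Guhr \cite{KKG} treated these theorems systematically on flat superspaces, by turning the Grassmann integration of an invariant function into a differential operator. They asked for extensions to curved superspaces and to integrands with many invariants. Both occur in the sigma model. Its main problem is whether the non-compact symmetry is spontaneously broken at strong coupling, which would be the Anderson transition from an insulator to a metal. The obstacle is that Grassmann integration does not leave a manifestly positive weight.

Efetov \cite{Efe85} and Zirnbauer \cite{Zir86} found the transition on the Bethe lattice by a non-rigorous analysis of a recursion. Zirnbauer \cite{Zir91} then introduced the simpler $H^{2|2}$ model, which has no compact sector and has a positive weight. That model is known to have a transition on $\mathbb{Z}^d$, $d\geq3$ \cite{DSZ,DS}, and its critical behavior on trees is understood \cite{PW}. For Efetov's model itself there are rigorous results in one dimension \cite{SS}. To our knowledge, the broken phase has not been established on any graph.

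A related line of work concerns extended states of random Schr\"odinger operators on non-amenable graphs. The proofs known to us, such as those of Klein \cite{Kle}, Aizenman and Warzel \cite{AW}, and Klein and Sadel \cite{KS}, use the recursion of an underlying tree. On hyperbolic lattices, which have no such recursion, the transition has been observed numerically \cite{CMB}.

We prove the transition for Efetov's model, in all three Dyson classes, on every non-amenable unimodular transitive graph. Let $h$ be the spin component which represents the local density of states. At small coupling $b$, the expectation $\langle h^{1/2}\rangle$ decays exponentially in the distance to a fixed boundary. On the other hand, in every finite volume,
\begin{equation}\label{main}
 \langle h^{1/2}\rangle^2\geq\frac2\pi\,\frac{\varepsilon(b)-\lambda}{1-\lambda}.
\end{equation}
Here $\lambda<1$ is the spectral radius of the simple random walk, and $\varepsilon(b)$ is an integral over a single spin which tends to $1$ as $b\to\infty$.

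Our first tool is an integral theorem of the colour--flavour type. In the unitary class it is a form of Zirnbauer's transformation \cite{Zir96a,Zir21}, and the existence of versions for other symmetric spaces was announced in Ref.~\onlinecite{Zir98}. We give one proof for the three classes. The theorem identifies the sigma model with a limit of networks of random scatterers, a correspondence familiar in mesoscopic physics \cite{IWZ,Bro}. The main new step is a correlation inequality for one edge in an arbitrary environment. We combine it with the known spectral bound for factors of independent variables on non-amenable graphs \cite{LN}. Our use of the boundary condition resembles the martingale of Sabot and Zeng \cite{SZ}. The insulating phase is treated with fractional moments \cite{AM,PSSS}.

Section II contains the integral theorem, Sec.~III the positive representation, and Sec.~IV the edge inequality. In Sec.~V we deduce the transition and the existence of extended states. Appendix A collects the estimates which justify our operations on Berezin integrals.

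\section{An integral theorem on Efetov's superspaces}

For $\beta=1,2,4$ let $\F=\mathbb{R},\mathbb{C},\mathbb{H}$. We write $N\times N$ matrices over $\F$ as complex $d\times d$ matrices, where $d=N$ for $\beta=1,2$ and $d=2N$ for $\beta=4$. The $N$ coordinates of $\F^N$ are called orbitals. Put
\[
 W=\mathbb{C}^{1|1},\ \gamma=1\quad(\beta=2),\qquad W=\mathbb{C}^{2|2},\ \gamma=\tfrac12\quad(\beta=1,4),\qquad\alpha=\gamma d/N.
\]
For $\beta=1$ we give $\mathbb{C}^d$ and the bosonic part $W_B$ the standard symmetric form, and the fermionic part $W_F$ the standard skew form. For $\beta=4$ the two kinds of forms are exchanged. The adjoint with respect to these forms, their sums and their tensor products is written $A^t$. We call $A$ \emph{admissible} if $A^t=A$. For $\beta=2$ every matrix is admissible. Thus the Hermitian matrices over $\F$ are the admissible Hermitian ones.

Let $V=W\oplus W$ and $\Lambda=\diag(1_W,-1_W)$. Let $G$ be the complex supergroup ${\rm GL}(V)$ for $\beta=2$, and $\{g:g^t\Lambda g=\Lambda\}$ otherwise. Let $G_0$ be the identity component of the group of its numerical elements $\diag(g_B,g_F)$ with $g_B^*\Lambda g_B=\Lambda$ and $g_F$ unitary. Efetov's superspace $X$ consists of the supermatrices
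\begin{equation}\label{Q}
 Q=g\,e^{\Theta}\Lambda e^{-\Theta}g^{-1},\qquad g\in G_0,
\end{equation}
where $\Theta$ lies in the Lie superalgebra of $G$, has only Grassmann entries, and anticommutes with $\Lambda$. The matrix $\Lambda Q$ is admissible and has superdeterminant one. Its body is positive definite in the boson--boson block and unitary in the fermion--fermion block. On a dense open set,
\begin{equation}\label{Z}
 \Lambda Q=\frac{1-\cZ}{1+\cZ},\qquad\cZ=\begin{bmatrix}0&Z\\ \tilde Z&0\end{bmatrix},
\end{equation}
with $\tilde Z=Z^t$ if $\beta\neq2$. The space $X$ has equally many even and odd coordinates. It carries a Berezin measure $dQ$ which is invariant under the Lie superalgebra of $G$ \cite{Zir96b}. We normalize $dQ$ so that the induced flat measure on the tangent space at $\Lambda$ gives $\exp(-\Str Z\tilde Z)$ the integral one.

An even supermatrix $\cA$ is \emph{accretive} if the body of $\cA_{BB}$ has positive definite real part. For admissible accretive $\cA$ on $\mathbb{C}^d\otimes V$ we set
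\[
 \Sdet^{-\gamma}\cA={\det}^{-\gamma}\cA_{BB}\ {\det}^{\gamma}\left(\cA_{FF}-\cA_{FB}\cA_{BB}^{-1}\cA_{BF}\right).
\]
For $\gamma=1/2$ the last factor is a Pfaffian. Both factors are holomorphic and are normalized to $1$ at $\cA=1$.

A \emph{Cauchy matrix} is a random Hermitian $N\times N$ matrix $K$ over $\F$ with density proportional to $\prod_j(1+k_j^2)^{-\beta(N-1)/2-1}$, where $k_1,\dots,k_N$ are its eigenvalues. Write
\[
 c(K)=(1+iK)(1-iK)^{-1}.
\]
Then $S=c(K)$ belongs to Dyson's circular ensemble \cite{Hua,Bro}. That is, its law is invariant under $S\to g'Sg$ for unitary $g,g'$, where $g'=g^t$ if $\beta\neq2$. In particular, it is invariant under multiplication by a phase.

\begin{theorem}[Integral theorem]\label{t1}\ \\
There is a number $N_0$ with the following property. Let $K=\bigoplus_xK_x$ be a finite direct sum of independent Cauchy matrices of sizes $N_x\geq N_0$. Let $\cA$ be an admissible accretive supermatrix on $(\bigoplus_x\mathbb{C}^{d_x})\otimes V$. Then
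\begin{equation}\label{int}
 \int\Sdet^{-\gamma}\Big(\cA+\bigoplus_x1\otimes\Lambda Q_x\Big)\prod_xdQ_x=\E\,\Sdet^{-\gamma}(\cA-iK\otimes\Lambda).
\end{equation}
\end{theorem}
\textbf{Proof:}\\
By Appendix A both sides converge and are holomorphic in $\cA$. It suffices to compare their Taylor series at $\cA=1$. Write $\cA=(1-\cM)/(1+\cM)$ and $-iK\otimes\Lambda=(1-\hat S)/(1+\hat S)$, where $\hat S=\diag(S,S^{-1})\otimes1_W$. We have $\Sdet(1+\hat S)=1$ and
\[
 \frac{1-\cM}{1+\cM}+\frac{1-\cY}{1+\cY}=2(1+\cM)^{-1}(1-\cM\cY)(1+\cY)^{-1}.
\]
With $\omega_N=\Sdet^{\alpha N}(1+\cZ)$, the claim therefore becomes
\[
 \int\Sdet^{-\gamma}\Big(1-\cM\bigoplus_x1\otimes\cZ_x\Big)\prod_x\omega_{N_x}(Q_x)\,dQ_x=\E\,\Sdet^{-\gamma}(1-\cM\hat S).
\]
By Wick's theorem, $\Sdet^{-\gamma}(1-\cM\cY)$ is the formal Gaussian average, with covariance $\cM$, of the exponential of $\gamma$ times the quadratic form of $\cY$. These exponentials factorize over $x$. Hence we only need to show, for one site, that the formal power series
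\begin{equation}\label{F}
 F_1=\int\omega_N\,e^{\gamma\tr(\tilde\phi Z\chi+\tilde\chi\tilde Z\phi)}\,dQ,\qquad F_2=\E\,e^{\gamma\tr(AS+BS^{-1})}
\end{equation}
agree. Here $\phi,\chi:\mathbb{C}^d\to W$ and $\tilde\phi,\tilde\chi:W\to\mathbb{C}^d$ are even matrices of variables, $A=\tilde\phi\phi$ and $B=\tilde\chi\chi$. For $\beta=2$ the four matrices are independent. Otherwise $\tilde\phi=\phi^t$ and $\tilde\chi=\chi^t$.

A covariance of rank one evaluates each homogeneous term of the exponential at a point, up to a nonzero factor. Thus the coefficients of the integrand of $F_1$ are linear combinations of Taylor coefficients of the integrand in Eq.~\eqref{int}. They extend smoothly from the chart \eqref{Z} to $X$ and obey the bounds of Appendix A.

Let $L_Y$ generate $\phi\to\phi\,e^{tY}$, and put $\mathcal{C}=\sum_{a,b}L_{e_{ab}}L_{e_{ba}}$, where $e_{ab}$ are the matrix units. We claim that both series solve
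\begin{equation}\label{pde}
 \mathcal{C}F=\tr(AB)\,F.
\end{equation}

We begin with $F_1$. Put $D=\tilde\chi\tilde Z\phi$. In all three classes the part of the exponent which depends on $\phi$ is $\tr D$. Hence $\mathcal{C}$ multiplies the integrand by $\tr D^2+d\tr D$. Since $Q=(1+\cZ)\Lambda(1+\cZ)^{-1}$, an admissible off-diagonal matrix $\cX$ generates the symmetry $\delta\cZ=\cX-\cZ\cX\cZ$ of $dQ$. Under it, $\delta\ln\Sdet(1+\cZ)=-\Str\cZ\cX$. Choose the upper right block of $\cX$ to be $\phi\tilde\chi$. Choose the lower left block to be $0$ for $\beta=2$ and $\chi\tilde\phi$ otherwise. Then $\ln\omega_N$ changes by $-d\tr D$, and the exponent changes by $\tr AB-\tr D^2$. The integral of the variation vanishes, which is Eq.~\eqref{pde}.

For $F_2$, let $L'_Y$ generate $\tilde\chi\to e^{tY}\tilde\chi$. The invariance of the circular ensemble gives $L_YF_2=L'_YF_2$, and $L$ commutes with $L'$. Therefore $\mathcal{C}F_2=\sum L_{e_{ab}}L'_{e_{ba}}F_2$. This operator multiplies the integrand by
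\[
 \sum_{a,b}\tr(SAe_{ab})\tr(e_{ba}BS^{-1})=\tr AB,
\]
which proves Eq.~\eqref{pde} for $F_2$.

The operator $\mathcal{C}$ is the Casimir operator of ${\rm GL}(d)$. On a polynomial representation with highest weight $m_1\geq\dots\geq m_d\geq0$ it equals $\sum_im_i^2+\sum_{i<j}(m_i-m_j)$. So it is invertible on polynomials of positive degree in $\phi$, and Eq.~\eqref{pde} determines $F$ from its part of degree zero in $\phi$. By invariance under $S\to e^{i\theta}S$, this part of $F_2$ is $1$. For $F_1$ it is $c_N=\int\omega_NdQ$; for $\beta=2$ we use here the invariance under conjugation by $e^{i\theta\Lambda}$. Thus $F_1=c_NF_2$, and Eq.~\eqref{int} holds up to the factor $\prod_xc_{N_x}$.

Finally, take one site with $N+1$ orbitals and $\cA=\diag(1_N,\delta)\otimes1_V$, $\delta>0$. The expectation in Eq.~\eqref{int} is $1$, and the integral tends to $c_N$ as $\delta\to0$. Hence $c_{N+1}=c_N$. Since $c_N\to1$ by Appendix A, all $c_N$ equal $1$.\hfill$\square$\\

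If $\cA=\diag(A_1,A_2)\otimes1_W$, the integrand is invariant under the stabilizer of $\Lambda$, and Eq.~\eqref{int} says that the integral equals the value of the integrand at $\Lambda$. This is the usual Cauchy-like theorem. For general $\cA$ the evaluation at a point is replaced by a probability measure.

\section{A positive representation of the sigma model}

Let $\sG$ be a connected graph of bounded degree, and let $\Omega$ be a finite proper subset of its vertices. Efetov's model with coupling $b>0$ is
\begin{equation}\label{model}
 \langle F\rangle_\Omega=\int F\,\exp\Big(-\alpha b\sum_{xy}\Str Q_xQ_y\Big)\prod_{x\in\Omega}dQ_x,\qquad Q_y=\Lambda\ \text{ for }y\notin\Omega.
\end{equation}
The sum runs over the edges which meet $\Omega$.

Let $W_1$ be the first coordinate line of $W_B$ for $\beta=1$, and $W_1=W_B$ otherwise. Let $\Pi$ be the orthogonal projection onto $\{(u,u):u\in W_1\}\subset V$. We define
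\begin{equation}\label{h}
 \Pi Q\Lambda\Pi=h(Q)\,\Pi,\qquad\varepsilon(b)=\int h(Q)^{1/2}e^{-\alpha b\Str\Lambda Q}\,dQ.
\end{equation}
For $\beta=4$ the left side of the first equation is scalar because it is admissible. The function $h$ has positive body. Its distribution is that of the normalized local density of states, the order parameter of the Anderson transition \cite{MF}. By Appendix A,
\begin{equation}\label{epslim}
 \lim_{b\to\infty}\varepsilon(b)=1.
\end{equation}

We now introduce the random operator behind Eq.~\eqref{model}. Every edge $xy$ gives $M$ orbitals to $x$ and $M$ orbitals to $y$. The hopping matrix $J$ joins the $j$th of these orbitals at $x$ to the $j$th at $y$ with amplitude $v>0$. Each vertex carries an independent Cauchy matrix $K_x$ of size $M\deg x$. Then
\begin{equation}\label{H}
 H=K+J,\qquad K=\bigoplus_xK_x,
\end{equation}
is a multi-orbital version of Lloyd's model \cite{Llo}. It is self-adjoint because $J$ is bounded.

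For $\IM w\geq0$ put $S=c(K)$, $R=c(J+w)$ and $U=SR$. The matrix $S_x$ scatters the waves arriving at $x$, and $R$ carries outgoing waves along the edges. On each edge $R$ has the form
\[
 \begin{bmatrix}a&a'\\a'&a\end{bmatrix}\otimes1_M.
\]
For $\IM w>0$ we have $\|R\|<1$. For real $w=E$ the matrix $R$ is unitary and
\begin{equation}\label{T}
 |a'|^2=T(E)=\frac{4v^2}{(1+(E+v)^2)(1+(E-v)^2)}.
\end{equation}
We define
\begin{equation}\label{varrho}
\begin{split}
 \varrho=\RE\frac{1+U}{1-U}&=(1-U)^{-1}(1-UU^*)(1-U^*)^{-1}\\
 &=(1-U^*)^{-1}(1-U^*U)(1-U)^{-1},
\end{split}
\end{equation}
and $\nu_x=d_x^{-1}\tr\varrho_{xx}$. The algebraic identity
\begin{equation}\label{cay}
 2\big(1-c(K)c(\Sigma)\big)^{-1}=i(1+iK)(K+\Sigma)^{-1}(1-iK)+1-iK
\end{equation}
gives
\begin{equation}\label{ldos}
 \varrho_{xx}=-(1+iK_x)\,\IM\big[(H+w)^{-1}\big]_{xx}\,(1-iK_x).
\end{equation}
On infinite graphs this follows by exhaustion with finite ones. So $\nu_x\geq0$ is a weighted local density of states. For $\IM w>0$, phase invariance gives $\E U^n=0$ for $n\geq1$, and hence
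\begin{equation}\label{mean}
 \E\nu_x=1.
\end{equation}

To \emph{switch off} a vertex $y$ means to set $S_y=0$, or equivalently $K_y=i$. The \emph{wired system} in $\Omega$ has all vertices outside $\Omega$ switched off. Let $U^{(x)}$ be $U$ with $x$ switched off. The reflection matrix of the surroundings of $x$ is $r_x=[R(1-U^{(x)})^{-1}]_{xx}$. It is an admissible contraction, it does not depend on $K_x$, and
\begin{equation}\label{load}
 \big[(1-U)^{-1}\big]_{xx}=(1-S_xr_x)^{-1}.
\end{equation}
By Eq.~\eqref{cay}, $r_x=c(\Sigma_x)$, where $[(H+w)^{-1}]_{xx}=(K_x+\Sigma_x)^{-1}$. In finite systems with real $w$, the inverses of $1-U$ and $1-U^{(x)}$ exist almost surely, again by phase invariance.

Next we consider a single vertex with a given admissible contraction $r$ on $N$ orbitals. We enlarge its Cauchy matrix by one orbital, labelled $0$, to the Cauchy matrix $K^+=\left[\begin{smallmatrix}k&\xi^*\\ \xi&K\end{smallmatrix}\right]$. With $S^+=c(K^+)$ in the same block form, define the scalars
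\begin{equation}\label{rho}
 r'=S^+_{00}+S^+_{01}\,r\,(1-S^+_{11}r)^{-1}S^+_{10},\qquad\rho(r)=\frac{1-|r'|^2}{|1+r'|^2}.
\end{equation}
Suppose that $r=c(\Sigma)$. Writing the incoming and outgoing waves as $(1\mp iK^+)\psi$ and eliminating $\psi_1$, we find
\begin{equation}\label{cG}
 r'=c(\cG),\qquad\cG=k-\xi^*(K+\Sigma)^{-1}\xi,\qquad\rho(r)=\IM\cG.
\end{equation}
For $\beta=4$ we count each Kramers pair of eigenvalues or singular values once.

\begin{lemma}\label{l1}\ \\
(a) The law of $\rho(r)$ is that of $\sum_j\mu_j|z_j|^2$, where $\mu_1,\dots,\mu_N$ are the eigenvalues of $\RE[(1+Sr)/(1-Sr)]$ and $z\in\F^N$ is independent of $S$, with density proportional to $(1+|z|^2)^{-\beta N-1}$. Moreover $\E|z|^2=1$ and $\lim_{N\to\infty}\sqrt N\,\E|z_1|\geq\sqrt{2/\pi}$.\\
(b) The law of $r'$ is rotation invariant and depends only on the singular values of $r$. If $r$ is unitary then $\rho(r)=0$. Otherwise $\E\rho(r)=1$.\\
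(c) $\E\rho(r)^{1/2}$ is a continuous non-increasing function of each singular value. A singular value equal to $1$ may be deleted together with its orbital.
\end{lemma}
\textbf{Proof:}\\
Put $\xi=(1+K^2)^{1/2}z$. The Schur complement of $K+i$ in $K^++i$ is $k+i-\xi^*(K+i)^{-1}\xi$, and its imaginary part is $1+|z|^2$. We insert this into the density of $K^+$ and integrate over $k$. With the Jacobian $\prod_j(1+k_j^2)^{\beta/2}$, the result is proportional to
\[
 \prod_j(1+k_j^2)^{-\beta(N-1)/2-1}\,(1+|z|^2)^{-\beta N-1}.
\]
So $K$ is a Cauchy matrix and is independent of $z$. We may write $z=g/\sqrt\Gamma$, where $g$ has density proportional to $e^{-|g|^2}$ and $\Gamma$ is an independent gamma variable of shape $\beta N/2+1$. This gives $\E|z|^2=1$. It also shows that $\sqrt N\,\E|z_1|$ tends to the mean modulus of a Gaussian element of $\F$ of variance one, which is at least $\sqrt{2/\pi}$.

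The first assertion of (b) follows from the invariance of the law of $S^+$. Indeed, $r=g'r_0g$ with $r_0\geq0$ diagonal and $g,g'$ unitary, where $g'=g^t$ if $\beta\neq2$. After multiplying $r$ by a phase we may assume $r=c(\Sigma)$. Then $\rho(r)=z^*Yz$ with
\[
 Y=-(1+K^2)^{1/2}\,\IM(K+\Sigma)^{-1}\,(1+K^2)^{1/2}.
\]
This matrix is Hermitian over $\F$. By Eq.~\eqref{cay} it is unitarily equivalent to $\RE[(1+Sr)/(1-Sr)]$. Since $z$ is isotropic, (a) follows. By Eq.~\eqref{varrho}, $Y=0$ precisely if $r$ is unitary. Otherwise $|r'|<1$ almost surely, and $\rho(r)$ is a Poisson kernel at a uniform angle, so its mean is $1$.

For (c) let $r$ be diagonal. As a function of one entry, $\rho(r)$ is non-negative and harmonic in the unit disc. Hence $\rho^{1/2}$ at a point dominates its Poisson average over every larger circle about the origin, of radius at most $1$. The law of $\rho$ is constant along such a circle, which gives the monotonicity. Continuity follows from almost sure continuity and $\E\rho\leq1$. An entry of modulus one can be rotated to $-1$. This makes the corresponding entry of $\Sigma$ infinite and removes the orbital from Eq.~\eqref{cG}. The remaining submatrix of $K^+$ is a Cauchy matrix, as shown above.\hfill$\square$

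\begin{theorem}[Positive representation]\label{t2}\ \\
Let $o\in\Omega$, and let $r_o$ be the reflection matrix in the wired system with $v^2=b/M$ and $w=0$. Then $\langle1\rangle_\Omega=1$ and
\begin{equation}\label{rep}
 \langle h(Q_o)^s\rangle_\Omega=\lim_{M\to\infty}\E\rho(r_o)^s,\qquad0<s<1.
\end{equation}
\end{theorem}
\textbf{Proof:}\\
We first take $w=i\eta$ with $0<\eta\leq1/M$. Denote by $[F]$ the integral \eqref{model} in which the weight of each edge is replaced by
\begin{equation}\label{edge}
 \Sdet^{-\alpha M}\begin{bmatrix}\eta+\Lambda Q_x&-iv\Lambda\\-iv\Lambda&\eta+\Lambda Q_y\end{bmatrix}.
\end{equation}
For $Q_y=\Lambda$ this equals $\Sdet^{-\alpha M}(\eta+v^2/(1+\eta)+\Lambda Q_x)$. The elimination of a vertex with $K_y=i$ adds the matching term $iv^2/(1+\eta)$ to $H+w$. Hence the product of the edge weights is the integrand of Eq.~\eqref{int} with $\cA=\diag(-i\Sigma,i\Sigma^*)\otimes1_W$, where $(K+\Sigma)^{-1}$ is the wired resolvent restricted to $\Omega$.

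Add one orbital at $o$, and on it give $\cA$ the block $\delta+\sigma\Pi$, with $\delta>0$ and $\sigma\geq0$. We apply Theorem \ref{t1}. On the right side we eliminate all the old orbitals, whose block has superdeterminant one. Since $\alpha\operatorname{rank}\Pi=\beta/2$, we obtain
\[
 \big[\Sdet^{-\alpha}(\delta+\sigma\Pi+\Lambda Q_o)\big]=\E\Big(1+\sigma\IM\frac{-1}{\cG+i\delta}\Big)^{-\beta/2},
\]
where $\cG$ is given by Eq.~\eqref{cG} for $r=r_o$. We have $c(-1/\cG)=-c(\cG)$, so $-1/\cG$ and $\cG$ have the same law by Lemma \ref{l1}(b). Letting $\delta\to0$ gives
\[
 \big[(1+\sigma h(Q_o))^{-\beta/2}\big]=\E\,(1+\sigma\rho(r_o))^{-\beta/2}.
\]
In particular $[1]=1$. We subtract both sides from $1$ and integrate against $\sigma^{-1-s}d\sigma$. This yields $[h(Q_o)^s]=\E\rho(r_o)^s$.

At $\eta=0$ the weight \eqref{edge} is $\Sdet^{-\alpha M}(1+bQ_xQ_y/M)$, which tends to $\exp(-\alpha b\Str Q_xQ_y)$. We let $\eta\to0$ and then $M\to\infty$. On the left, Appendix A gives dominated convergence. On the right, $\rho^s$ is uniformly integrable because $\E\rho\leq1$.\hfill$\square$\\

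We write
\[
 \varepsilon_M(T)=\E\rho\big(\sqrt{1-T}\,1_M\big)^{1/2}.
\]
By Lemma \ref{l1} this is continuous and non-decreasing in $T\in[0,1]$. Theorem \ref{t2}, applied to a graph with one edge, shows that
\begin{equation}\label{epsM}
 \lim_{M\to\infty}\varepsilon_M\Big(\frac{4b/M}{(1+b/M)^2}\Big)=\varepsilon(b).
\end{equation}

\section{A correlation inequality for one edge}

The next theorem says that neighboring values of $\nu$ are close to each other in the mean when $\varepsilon_M$ is close to $1$. The bound does not depend on the graph, and it does not deteriorate as $\IM w\to0$.

\begin{theorem}[Edge inequality]\label{t3}\ \\
Let $\sG$ be a regular graph, finite or infinite, with no vertex switched off. For every edge $xy$ and $\IM w>0$,
\begin{equation}\label{edgeineq}
 \E\sqrt{\nu_x\nu_y}\ \geq\ \bar\varepsilon_M(w):=\frac1\pi\int_{\mathbb{R}}\frac{\IM w}{|E-w|^2}\,\varepsilon_M(T(E))\,dE.
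\end{equation}
\end{theorem}
\textbf{Proof:}\\
Every vertex has the same number $N$ of orbitals. Restrict $H$ to a finite set of vertices containing $x$ and $y$, keeping the orbitals of the cut edges, and replace $S_x$ by $tS_x$ with $0\leq t<1$. The norm of $R$ stays bounded away from $1$. By the Neumann series, $\nu_x$ and $\nu_y$ converge uniformly to their original values as the set increases to $\sG$ and $t\to1$. So we may work with this finite system.

For each realization, $\nu_x$ and $\nu_y$ are non-negative harmonic functions of $w$. They dominate the Poisson integrals of their boundary values. The geometric mean is increasing and concave, so $\sqrt{\nu_x\nu_y}$ has the same property. It thus suffices to prove, for real $w=E$, that
\begin{equation}\label{real}
 \E\sqrt{\nu_x\nu_y}\geq\varepsilon_M(T(E)).
\end{equation}

Now waves are lost only at $x$. The matrix $r_x$ is unitary, and $1-UU^*=(1-t^2)P_x$, where $P_x$ projects onto the orbitals of $x$. Put $Y=[(1-U^{(x)})^{-1}]_{yx}$, which does not depend on $S_x$. The columns of $(1-U)^{-1}P_x$ solve $\psi=U\psi$ away from $x$. Hence $[(1-U)^{-1}]_{yx}=Y[(1-U)^{-1}]_{xx}$, and Eqs.~\eqref{varrho} and \eqref{load} give
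\begin{equation}\label{transport}
 \varrho_{yy}=Y\varrho_{xx}Y^*,\qquad\varrho_{xx}=\RE\frac{1+tS_xr_x}{1-tS_xr_x}.
\end{equation}

We condition on all scattering matrices except $S_x$. Write $r_x=g'g$ with $g,g'$ unitary and $g'=g^t$ if $\beta\neq2$. Then $S_xr_x=g^{-1}(gS_xg')g$, and $gS_xg'$ belongs to the circular ensemble. Its law is invariant under conjugation by the unitary group of $\F^N$. Consequently
\[
 g\varrho_{xx}g^{-1}=\sum_{j=1}^Np_j\,u_ju_j^*,\qquad p_j\geq0,\qquad\E\sum_jp_j=N,
\]
where each $u_j$ is uniform on the unit sphere of $\F^N$ and independent of $(p_1,\dots,p_N)$. Put $B=gY^*Yg^{-1}$. Let $B_s=(B+B^t)/2$ for $\beta\neq2$, and $B_s=B$ for $\beta=2$. Since $u_ju_j^*$ is admissible,
\[
 \nu_x=\frac1N\sum_jp_j,\qquad\nu_y=\frac1N\sum_jp_j\,u_j^*B_su_j.
\]
The Cauchy--Schwarz inequality gives $\sqrt{\nu_x\nu_y}\geq N^{-1}\sum_jp_j(u_j^*B_su_j)^{1/2}$. Thus the conditional expectation of $\sqrt{\nu_x\nu_y}$ is at least $m(B_s)$. Here, for a matrix with eigenvalues $\mu_1,\dots,\mu_N$,
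\[
 m=\E_u\Big(\sum_l\mu_l|u^{(l)}|^2\Big)^{1/2},
\]
and $u^{(l)}$ are the components of a uniform unit vector in $\F^N$.

At $t=0$, Eq.~\eqref{transport} reads $\varrho_{yy}=YY^*$. Therefore
\[
 YY^*=\RE\frac{1+S_y\tilde r}{1-S_y\tilde r},
\]
where $\tilde r$ is the reflection matrix at $y$ when $x$ is switched off. In particular the spectrum of $YY^*$ consists of Kramers pairs if $\beta=4$, as in Lemma \ref{l1}(a). The matrices $B$ and $B^t$ have this same spectrum, which therefore majorizes that of $B_s$. The function $m$ is symmetric and concave in the eigenvalues, so $m(B_s)\geq m(YY^*)$. By Lemma \ref{l1}(a) and $\E|z|\leq1$,
\[
 \E\sqrt{\nu_x\nu_y}\geq\E\,m(YY^*)\geq\E\rho(\tilde r)^{1/2}.
\]

When $x$ is switched off, a wave which leaves $y$ along the edge $xy$ is either reflected at once or lost. No other wave returns to $y$ along this edge. Hence $\tilde r=a1_M\oplus\tilde r_1$ with $|a|^2=1-T(E)$, and the rest of the graph enters only through $\tilde r_1$. By Lemma \ref{l1}(c), $\E\rho^{1/2}$ does not increase if we raise the singular values of $\tilde r_1$ to $1$ and delete them. This proves Eq.~\eqref{real}.\hfill$\square$\\

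From now on $\sG$ is infinite, connected and vertex-transitive. It is \emph{unimodular} if $\sum_yf(o,y)=\sum_yf(y,o)$ for every non-negative $f$ which is invariant under the automorphisms. All Cayley graphs and all regular tilings of the hyperbolic plane have this property. Let $P$ be the transition operator of the simple random walk on $\ell^2(\sG)$, and let $\lambda=\|P\|$. By Kesten's criterion, $\lambda<1$ precisely if $\sG$ is non-amenable. See Ref.~\onlinecite{LP} for these facts.

\begin{theorem}[Non-amenable graphs]\label{t4}\ \\
Let $\sG$ be transitive, unimodular and non-amenable. Then, for $\IM w>0$,
\begin{equation}\label{gap}
 \big(\E\nu_o^{1/2}\big)^2\geq\frac{\bar\varepsilon_M(w)-\lambda}{1-\lambda}.
\end{equation}
\end{theorem}
\textbf{Proof:}\\
Put $f_x=\nu_x^{1/2}$. Let $f_x^{(n)}$ be its conditional expectation given the matrices $K_z$ within distance $n$ of $x$. The covariance $C_n(x,y)$ of $f^{(n)}_x$ and $f^{(n)}_y$ is invariant and positive semidefinite, and it vanishes at distances above $2n$. It therefore defines a bounded positive operator on $\ell^2(\sG)$. By unimodularity, $(AB)(o,o)=(BA)(o,o)$ for bounded invariant operators. Hence
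\[
 \big((\lambda-P)C_n\big)(o,o)=\big(C_n^{1/2}(\lambda-P)C_n^{1/2}\big)(o,o)\geq0.
\]
As $n\to\infty$, $f_x^{(n)}\to f_x$ in mean square. With $\vartheta=\E f_o$ and Eq.~\eqref{mean} we get
\[
 \sum_yP(o,y)\,\E f_of_y-\vartheta^2\leq\lambda(1-\vartheta^2).
\]
By Theorem \ref{t3} the sum is at least $\bar\varepsilon_M(w)$. Solving for $\vartheta^2$ gives Eq.~\eqref{gap}.\hfill$\square$

\section{Applications}

\subsection{The Anderson transition in Efetov's model}

The group $G_0$ contains boosts which multiply $h$ by any positive number. By Theorem \ref{t2}, $0\leq\langle h^{1/2}\rangle_\Omega\leq1$. This expectation must therefore tend to zero if the symmetry is restored in the limit of infinite volume. A positive lower bound means that the symmetry is spontaneously broken.

\begin{theorem}[Anderson transition]\label{t5}\ \\
Let $\beta\in\{1,2,4\}$, let $\Omega$ be finite and let $o\in\Omega$.\\
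(i) Let $\sG$ be transitive, unimodular and non-amenable. If $\varepsilon(b)>\lambda$, which holds for all sufficiently large $b$, then
\begin{equation}\label{metal}
 \langle h(Q_o)^{1/2}\rangle_\Omega\geq\sqrt{\frac2\pi\,\frac{\varepsilon(b)-\lambda}{1-\lambda}}.
\end{equation}
(ii) There are absolute constants $c,C>0$ such that, on any infinite connected graph with degrees at most $\Delta$ and for $b\leq c\Delta^{-4}$,
\begin{equation}\label{insulator}
 \langle h(Q_o)^{1/2}\rangle_\Omega\leq C\,2^{-{\rm dist}(o,\Omega^c)}.
\end{equation}
\end{theorem}
\textbf{Proof:}\\
Put $v^2=b/M$, and write $\nu_o^\Omega$ for the wired system.

(i) Let $w=i\eta$. Multiply all $S_y$ with $y\notin\Omega$ by a common number $\zeta$. Then $\nu_o$ is harmonic for $|\zeta|\leq1$, and its value at $\zeta=0$ is $\nu_o^\Omega$. By phase invariance, $\nu_o^\Omega$ is thus the conditional expectation of $\nu_o$ given the matrices in $\Omega$. By Jensen's inequality it also satisfies Eq.~\eqref{gap}. We let $\eta\to0$, using Eq.~\eqref{mean} for uniform integrability. This replaces $\bar\varepsilon_M(w)$ by $\varepsilon_M(T(0))$. Lemma \ref{l1}(a) and the concavity of the square root give
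\[
 \E\rho(r_o)^{1/2}\geq\sqrt N\,\E|z_1|\ \E(\nu_o^\Omega)^{1/2}.
\]
Now let $M\to\infty$ and use Eqs.~\eqref{rep} and \eqref{epsM}. The hypothesis holds for large $b$ by Eq.~\eqref{epslim}.

(ii) In this part $\|\cdot\|$ is the Hilbert--Schmidt norm. We first show that, for every contraction $r$ and all matrices $A,B$,
\begin{equation}\label{frac}
 \E\|A(1-Sr)^{-1}B\|^{1/2}\leq C\big(\|A\|\,\|B\|\big)^{1/2}.
\end{equation}
For a complex unit vector $u$, the function $F(\zeta)=u^*(1+\zeta Sr)(1-\zeta Sr)^{-1}u$ has non-negative real part in the unit disc, and $F(0)=1$. Since $|F|^{1/2}\leq\sqrt2\,\RE F^{1/2}$, the mean of $|F|^{1/2}$ over the circle is at most $\sqrt2$. Phase invariance and polarization give
\[
 \E|u^*(1-Sr)^{-1}u'|^{1/2}\leq C(|u|\,|u'|)^{1/2}
\]
for all vectors $u,u'$. If $g,g'$ are independent standard complex Gaussian vectors, every matrix $Y$ satisfies $\|Y\|^{1/2}\leq C\,\E|g^*Yg'|^{1/2}$. Taking $u=A^*g$ and $u'=Bg'$ proves Eq.~\eqref{frac}.

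Consider the wired system at $w=0$. We have $M|a'|^2\leq4b$, and $|a|\geq1/2$ for large $M$. For $x\in D\subset\Omega$, let $U_D$ be obtained by switching off $D$ as well, and put
\[
 L(x,D)=P_{\Omega^c}R(1-U_D)^{-1}P_x.
\]
This is the amplitude for a wave which leaves $x$ to arrive outside $\Omega$. Consider the columns of $L(x,D)$ which belong to an edge $xy$. They vanish if $y\in D$, and their norm is at most $C\sqrt b$ if $y\notin\Omega$. In the remaining case they form the matrix
\[
 L(y,D\cup\{y\})\,(1-S_yr)^{-1}S_y\,a'\iota.
\]
Here $r$ is the reflection matrix at $y$ with $D$ switched off, and $\iota$ is the inclusion of the orbitals of $y$ on this edge. As $x$ is switched off, $r\iota=a\iota$. Hence
\[
 (1-S_yr)^{-1}S_y\iota=a^{-1}\big[(1-S_yr)^{-1}-1\big]\iota.
\]
Neither $r$ nor $L(y,D\cup\{y\})$ depends on $S_y$. So Eq.~\eqref{frac} gives
\[
 \E\|L(x,D)\|^{1/2}\leq C_1b^{1/4}\sum_{y\sim x,\ y\notin D}\E\|L(y,D\cup\{y\})\|^{1/2},
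\]
where a term with $y\notin\Omega$ is read as $1$. Choose $c$ so that $C_1\Delta b^{1/4}\leq1/4$. Iteration yields a sum over self-avoiding paths from $o$ to $\Omega^c$. Therefore $\E\|L(o,\{o\})\|^{1/2}\leq2\cdot4^{-n}$, where $n={\rm dist}(o,\Omega^c)$.

Conservation of flux says that $1-r_o^*r_o=L^*L$ for $L=L(o,\{o\})$. By the last expression in Eq.~\eqref{varrho}, applied to $S_or_o$,
\[
 \nu_o^\Omega=d_o^{-1}\|L(1-S_or_o)^{-1}\|^2.
\]
Lemma \ref{l1}(a), Jensen's inequality and Eq.~\eqref{frac} with $B=1$ now give $\E\rho(r_o)^{1/4}\leq\E(\nu_o^\Omega)^{1/4}\leq C4^{-n}$. By H\"older's inequality and $\E\rho\leq1$, we have $\E\rho^{1/2}\leq(\E\rho^{1/4})^{2/3}\leq C2^{-n}$. Theorem \ref{t2} completes the proof.\hfill$\square$\\

For $\beta=2$ the integral \eqref{h} is known in closed form, see Eq.~(16) of Ref.~\onlinecite{TM}. With $g=2b$ and the modified Bessel functions ${\rm K}_0,{\rm K}_1$,
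\[
 \varepsilon(b)=\frac{(2g\cosh g-\sinh g)\,{\rm K}_0(g)+2g\sinh g\ {\rm K}_1(g)}{\sqrt{2\pi g}}.
\]

\subsection{Extended states of the Lloyd model}

We now keep $M$ and $v$ fixed, so that Eq.~\eqref{H} is a random Schr\"odinger operator with independent, identically distributed matrix potentials.

\begin{theorem}[Absolutely continuous spectrum]\label{t6}\ \\
Let $\sG$ be transitive, unimodular and non-amenable, and let
\[
 I=\{E\in\mathbb{R}:\varepsilon_M(T(E))>\lambda\}.
\]
Almost surely, $I$ is contained in the spectrum of $H$, and the spectrum in $I$ is purely absolutely continuous. For given $v$ and $E_0$, the set $I$ contains $[-E_0,E_0]$ for all sufficiently large $M$.
\end{theorem}
\textbf{Proof:}\\
The last assertion follows from Eqs.~\eqref{epslim} and \eqref{epsM} and the monotonicity of $\varepsilon_M$.

The matrices $r_x(w)$ are bounded and holomorphic. Hence, for almost every $E$, all limits $r_x(E+i0)$ exist almost surely. Fix such an $E\in I$ and take all quantities at $E+i0$. Since $r_x$ is independent of $S_x$, the matrix $1-S_xr_x$ is almost surely invertible, and
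\begin{equation}\label{bv}
 \varrho_{xx}=(1-S_xr_x)^{-1}S_x(1-r_xr_x^*)S_x^*(1-r_x^*S_x^*)^{-1}.
\end{equation}
Let $\mathcal{E}_x$ be the event that $r_x$ is not unitary. Up to a null set it is the event $\nu_x>0$. By Theorem \ref{t4} and uniform integrability it has positive probability. We show that it has probability one.

Let $xy$ be an edge, and let $\iota$ be the inclusion of the orbitals of $x$ on this edge. On $\mathcal{E}_x$ choose $u\neq0$, depending only on $r_x$, with $1-r_xr_x^*\geq uu^*$. The function $\iota^*(1-\zeta S_xr_x)^{-1}S_xu$ is rational in $\zeta$. Its value $\iota^*S_xu$ at $\zeta=0$ is almost surely nonzero. By phase invariance, so is its value at $\zeta=1$. Thus Eq.~\eqref{bv} gives $\iota^*\varrho_{xx}\iota\neq0$ almost surely on $\mathcal{E}_x$.

Suppose on the other hand that $\nu_y=0$, and let $w=E+i\eta$ with $\eta\to0$. Then $P_y\varrho^{1/2}\to0$. By Eq.~\eqref{varrho}, $(1-U)\varrho(1-U^*)=1-UU^*\to0$, so $P_y(1-U)\varrho^{1/2}\to0$ as well. Since $S_y$ is unitary, $P_yR\varrho^{1/2}\to0$. On the edge $xy$, the rows of $P_yR$ are $a$ times the coordinates at $y$ plus $a'$ times those at $x$, and $a'$ has a nonzero limit. We conclude that $\iota^*\varrho_{xx}\iota\to0$.

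It follows that $\mathcal{E}_x\setminus\mathcal{E}_y$ is a null set for all neighbors $x,y$. So all the events $\mathcal{E}_x$ agree up to null sets. As $\mathcal{E}_x$ does not depend on $K_x$, the common event is unchanged when finitely many matrices are resampled. By Kolmogorov's zero--one law it has probability one. Lemma \ref{l1}(a),(b) now gives
\begin{equation}\label{full}
 \nu_o(E+i0)>0\ \text{ almost surely},\qquad\E\nu_o(E+i0)=1.
\end{equation}

Let $\mathsf{P}$ be the spectral measure of $-H$, and put $\mu_o=d_o^{-1}\tr[(1+K_o^2)\mathsf{P}_{oo}]$. By Eq.~\eqref{ldos}, $\nu_o/\pi$ is the Poisson integral of $\mu_o$. Equation \eqref{mean} shows that $\E\mu_o=dE/\pi$. By Eq.~\eqref{full}, the absolutely continuous part of $\mu_o$ already has this expectation on $I$. Hence the singular part vanishes on $I$ almost surely, and the density is positive almost everywhere on $I$. The same holds at every vertex, and $\mu_x$ dominates the spectral measures of the orbitals of $x$. Since $I=-I$, the theorem follows.\hfill$\square$

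\section{Remarks and conclusions}

On flat superspaces, integration over the Grassmann variables alone produces a differential operator \cite{KKG}. On Efetov's spaces we integrated over all variables at once and obtained a probability measure. Its invariance under phases, together with the harmonicity of the local density of states, provides the inequalities which are not visible in the Berezin integral.

The edge inequality uses no geometry. For example, on a finite connected regular graph whose random walk has second eigenvalue $\lambda_2$, it implies at once that
\[
 \E\Big(|\sG|^{-1}\sum_x\nu_x^{1/2}\Big)^2\geq\frac{\bar\varepsilon_M(w)-\lambda_2}{1-\lambda_2}.
\]
On expanders this bound is uniform in the size of the graph and holds for arbitrarily small $\IM w$.

Several questions are not settled here. On $\mathbb{Z}^d$ we have $\lambda=1$, so we obtain only the insulating phase there. We have not shown that the two phases are separated by a single critical coupling. Nor do we expect the condition $\varepsilon(b)>\lambda$ to be sharp. On a tree with branching number $m$ one has $\lambda=2\sqrt m/(m+1)$, whereas the predicted critical point is $\varepsilon(b)=1/m$ \cite{Efe85,Zir86}.

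\appendix

\section{Estimates for the Berezin integrals}

In the parametrization \eqref{Q}, let $\|F\|(g)$ be the sum of the absolute values of the coefficients of $F$ in the Grassmann variables. This norm is submultiplicative. Since $dQ$ is invariant under $G_0$, we have $|\int F\,dQ|\leq C\int\|F\|\,dg$. Let $|g|$ be the operator norm. Then $|g|^{-p}$ is integrable for large $p$, and the body of $(\Lambda Q)_{BB}$ has extreme eigenvalues $|g|^{\pm2}$. We call a quantity \emph{tempered} if its norm is at most $C\prod_x|g_x|^p$, with $p$ independent of the numbers of orbitals. For example, $h^s$ is tempered, and so is $[1-(1+\sigma h)^{-\beta/2}]/\min(1,\sigma)$, uniformly in $\sigma>0$.

\emph{Convergence in Theorem \ref{t1}.} Let $\cA$ vary in a compact set. The body of the boson--boson block on the left of Eq.~\eqref{int} has a bounded inverse. The modulus of its determinant is at least the determinant of its real part, and hence at least $c\prod_x|g_x|^{2d_x}$. The body of the fermion--fermion block is bounded. Each Grassmann variable at $x$, and each derivative along the Lie superalgebra, costs at most a factor $C|g_x|^2$. So the integrand and its first derivatives are bounded by $C\prod_x|g_x|^{p-N_x}$ with a fixed $p$. For $N_x\geq N_0$ this gives convergence and holomorphy. A cutoff in $\Str\Lambda Q$ then shows that the variations used for Eq.~\eqref{pde} produce no boundary terms.

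On the right of Eq.~\eqref{int} we may multiply the matrix by $(1-iK\otimes\Lambda)^{-1}$, which has superdeterminant one. The product and the inverse of its boson--boson block are bounded uniformly in $K$. So the right side is holomorphic as well.

\emph{The limits $N\to\infty$ and $b\to\infty$.} The bodies of $\omega_1$ and $e^{-\alpha\Str\Lambda Q}$ have modulus less than $1$ except at $\Lambda$, and they decay at least like $|g|^{-1}$. In their $n$th powers, the nilpotent parts contribute a bounded power of $n$ times a tempered factor. Hence the integral outside a neighborhood of $\Lambda$ is exponentially small. Near $\Lambda$ we use the chart \eqref{Z}, where the logarithms of the two functions start with $-\alpha\Str Z\tilde Z$ and $-4\alpha\Str Z\tilde Z$. A common rescaling of all coordinates has Berezinian one. After rescaling by $n^{-1/2}$, the coefficients are dominated by a polynomial times a Gaussian. Our normalization of $dQ$ thus gives $c_N\to1$ and $\varepsilon(b)\to h(\Lambda)^{1/2}=1$.

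\emph{The edge weights.} Write the weight \eqref{edge} as $f^M$, with $v^2=b/M$ and $0\leq\eta\leq1/M$. Then
\[
 f=\Sdet^{-\alpha}(\eta+\Lambda Q_x)\,\Sdet^{-\alpha}\big(\eta+\Lambda Q_y+v^2\Lambda(\eta+\Lambda Q_x)^{-1}\Lambda\big).
\]
This equals $1$ at $\eta=v^2=0$, and its derivatives in $\eta$ and $v^2$ are tempered. So $M$ times the nilpotent part of $f$ is tempered, uniformly for large $M$. The body of the fermionic determinant has modulus at most $1+C/M$.

At $\eta=0$ the body of the bosonic determinant is
\[
 \det\big(1+v^2(Q_xQ_y)_{BB}\big)\geq1+v^2|g_x^{-1}g_y|^2.
\]
Its modulus increases with $\eta$, because the eigenvalues of the bosonic block in Eq.~\eqref{edge} have positive real parts. Only a bounded number of nilpotent factors can occur in the expansion of $f^M$. Thus, for every $q$ and all sufficiently large $M$,
\[
 \|f^M\|\leq C_q\,(|g_x||g_y|)^p\,|g_x^{-1}g_y|^{-q},
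\]
where $p$ does not depend on $q$. Every $x\in\Omega$ is joined by a path to a vertex with $g=1$, and $|g_x|$ is at most the product of the factors $|g_u^{-1}g_{u'}|$ along this path. For large $q$, the product of all edge weights with any tempered observable therefore has an integrable bound which is independent of $M$ and $\eta$.

\end{document}
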